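\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ct}{c_{\mathrm{top}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}
\title{Optimal topological overlap in bounded degree, and an exponential bound for point selection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{topological overlap number} of a $(d+1)$-uniform hypergraph is the largest $c$ such that every continuous map from its simplicial complex to $\R^d$ covers some point by a $c$-fraction of the hyperedges. Let $\ct(d)$ be its limit for complete hypergraphs. For every $d\ge2$ and $\e>0$ we construct arbitrarily large hypergraphs of bounded degree whose topological overlap number is at least $\ct(d)-\e$. This is best possible, and in the plane the constant is $2/9$. The corresponding result of Fox, Gromov, Lafforgue, Naor and Pach concerns affine maps. We also prove that $\ct(d)\ge 6^{-(d+1)}$. The previous lower bounds were of order $d^{-(1+o(1))d}$, even for affine maps of complete hypergraphs. It follows that the optimal constant in the Boros--F\"uredi--B\'ar\'any theorem is $e^{-\Theta(d)}$, as are its topological and bounded degree versions.
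\end{abstract}

\tableofcontents

\section{Introduction}

Draw a finite graph on the real line, with arbitrary paths as edges. A median of the vertices bisects the graph, and every edge that crosses the bisection passes through the median. In a complete graph this accounts for about half of the edges, and no more can be guaranteed. In a $k$-regular Ramanujan graph it accounts for a fraction at least $\frac12-O(k^{-1/2})$. Thus a graph of bounded degree can be forced to overlap almost as much as a complete graph, whether or not its edges are drawn straight. We prove the same in every dimension, and we show that the constant which replaces $\frac12$ decays only exponentially with the dimension.

\begin{definition}
Regard a $(d+1)$-uniform hypergraph $H=(V,E)$ as a $d$-dimensional simplicial complex. Its \emph{topological overlap number} $\ct(H)$ is the largest $c$ such that, for every continuous $f:H\to\R^d$, some point lies in the images of at least $c|E|$ hyperedges. Its \emph{overlap number} $c(H)\ge\ct(H)$ is defined in the same way, using only maps that are affine on each simplex. For the complete hypergraphs $K_n^{d+1}$ put
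\[
c(d)=\lim_{n\to\infty}c(K_n^{d+1}),\qquad \ct(d)=\lim_{n\to\infty}\ct(K_n^{d+1}).
\]
\end{definition}

The first limit exists by \cite{FGLNP}, and the second by Section~\ref{sec:upper}. Boros and F\"uredi \cite{BF} proved that $c(2)\ge 2/9$, and B\'ar\'any \cite{Ba} that $c(d)>0$. The bounds
\begin{equation}\label{eq:known}
\frac{2d}{(d+1)\,(d+1)!}\le \ct(d)\le c(d)\le\frac{(d+1)!}{(d+1)^{d+1}}
\end{equation}
are due to Gromov \cite{Gr} (see also Karasev \cite{Ka}) and to Bukh, Matou\v{s}ek and Nivasch \cite{BMN}, respectively. They give $\ct(2)=c(2)=2/9$. For large $d$ they are far apart: the upper bound is $e^{-(1+o(1))d}$ and the lower bound is $d^{-(1+o(1))d}$. The improvements in \cite{MW,KMS} do not change the latter order.

Gromov asked whether hypergraphs of bounded degree can have overlap numbers bounded away from zero. For affine maps, Fox, Gromov, Lafforgue, Naor and Pach \cite{FGLNP} showed that they can reach $c(d)-\e$, and that this is optimal. Dikstein and Hopkins \cite{DH} later gave explicit examples. For continuous maps, a positive answer was obtained by Kaufman, Kazhdan and Lubotzky \cite{KKL} for $d=2$ and by Evra and Kaufman \cite{EK} for all $d$. Both use Gromov's passage from cochain expansion to overlap, as developed by Dotterrer, Kaufman and Wagner \cite{DKW}. Dikstein and Dinur \cite{DD} improved the constant to $\exp(-O(d^7\log d))$, and bounded degree coboundary expanders of every dimension were recently announced in \cite{OAI}. To our knowledge, no construction of bounded degree was known to approach the constant of the complete complex for continuous maps, even in the plane.

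\begin{theorem}\label{thm:main}
For every $d\ge2$ and $\e>0$ there is $k_0$ with the following property. For every $k\ge k_0$ and every sufficiently large $n$ such that $d+1$ divides $kn$, there is a $k$-regular $(d+1)$-uniform hypergraph $H$ on $n$ vertices with
\[
\ct(H)\ge\ct(d)-\e\qquad\text{and}\qquad c(H)\ge c(d)-\e .
\]
\end{theorem}

The second inequality on its own is essentially \cite[Theorem 1.7]{FGLNP}. The first cannot be improved, by the following simple analogue of \cite[Theorem 1.6]{FGLNP}.

\begin{proposition}\label{prop:upper}
If $H_1,H_2,\dots$ are $(d+1)$-uniform hypergraphs and the maximum degree of $H_j$ is $o(|E(H_j)|)$, then $\limsup_j\ct(H_j)\le\ct(d)$.
\end{proposition}

Our second main result concerns the size of these optimal constants.

\begin{theorem}\label{thm:exp}
Let $\beta=\sqrt{10}\cdot5^{5/4}/4=5.91\ldots$ For every $d\ge1$,
\[
c(d)\ge\ct(d)\ge\beta^{-(d+1)} .
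\]
In particular, both $c(d)$ and $\ct(d)$ are $e^{-\Theta(d)}$.
\end{theorem}

\begin{corollary}
For every $d\ge2$ there are arbitrarily large $(d+1)$-uniform hypergraphs of bounded degree with $\ct(H)\ge6^{-(d+1)}$. For $d=2$ and any $\e>0$ one can achieve $\ct(H)\ge\frac29-\e$, and $\frac29$ is best possible.
\end{corollary}

Like B\'ar\'any's argument, the proof of Theorem~\ref{thm:exp} goes through Tverberg partitions. Vu\v{c}i\'c and \v{Z}ivaljevi\'c \cite{VZ} and Hell \cite{He} count partitions into $q$ parts by finding small invariant complexes of partitions that must contain a Tverberg partition. Their complexes have about $q^{(d+1)q/2}$ simplices. We use a product of spheres that has only about $\beta^{(d+1)q}$ simplices, and we let $q\to\infty$.

The hypergraphs of Theorem~\ref{thm:main} come from the Ramanujan cubical complexes of Jordan and Livn\'e \cite{JL}. Their hyperedges are tuples of vertices of a common high-dimensional cube, so each cube carries a complete hypergraph. Suppose that a map covers no point heavily. By expansion, each $x\in\R^d$ is then covered lightly by most cubes. We show that such a cube can be chosen to depend continuously on $x$, in a suitable sense. For $d\ge3$ we then assemble the chosen cubes into a single map of a complete hypergraph that covers no point heavily. For $d=2$ we apply Gromov's argument to them.

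Section~\ref{sec:exp} proves Theorem~\ref{thm:exp} and is independent of the later sections. Section~\ref{sec:family} extends the overlap theorem for a simplex to families of maps. Section~\ref{sec:cubes} establishes the properties of cubical complexes that we need. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Proposition~\ref{prop:upper} in Section~\ref{sec:upper}.

Throughout, $r=d+1$, and constants implicit in $O(\cdot)$ depend only on $d$. We call a continuous map $f$ from a finite simplicial complex to $\R^d$ \emph{generic} if for every $x\in\R^d$ there is a set $S_x$ of at most $d^2$ vertices that meets every face of dimension less than $d$ whose image contains $x$. Piecewise linear maps in general position are generic, because no $d+1$ pairwise disjoint faces of dimension less than $d$ have intersecting images. If $f'$ is close enough to $f$, then faces with a common point under $f'$ have a common point under $f$. Hence it suffices to prove lower bounds for generic maps, or generic affine maps. We freely extend maps to larger complexes.

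\section{Complete hypergraphs---Proof of Theorem~\ref{thm:exp}}\label{sec:exp}

Fix $s\ge1$, and let $G=\Z_5^s$ and $q=|G|=5^s$. For $1\le i\le s$ put
\[
b_i=2r\,5^{i-1},\qquad D_i=2b_i+1,\qquad D=D_1+\dots+D_s=r(q-1)+s .
\]
Label the vertices of a decagon cyclically by $(0,0),(0,1),(1,0),(1,1),\dots,(4,1)$, and let $\Z_5$ act by translating the first coordinate. Let $\Sigma_i$ be the join of $b_i+1$ such decagons, numbered $0,\dots,b_i$. This is the unit sphere of $\mathbb C^{b_i+1}$ with the standard free action of $\Z_5$. Give the vertex $(a,e)$ of the $j$th decagon the \emph{value} $a$ and the \emph{rank} $2j+e$. Every maximal simplex of $\Sigma_i$ has one vertex of each rank $0,\dots,D_i$.

Let $Z=\Sigma_1\times\dots\times\Sigma_s$, with the staircase triangulation. Its vertices are $s$-tuples of vertices. To obtain a maximal simplex, choose a maximal simplex of each $\Sigma_i$, start from the tuple of their vertices of rank $0$, and advance one coordinate at a time to the vertex of the next rank. Define the rank of a vertex of $Z$ to be the sum of the ranks of its coordinates, and its value to be the element of $G$ formed by their values. Every maximal simplex of $Z$ has one vertex of each rank $0,\dots,D$. The group $G$ acts freely and simplicially on $Z$, preserving ranks and translating values.

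\begin{lemma}\label{lem:count}
The complex $Z$ has at most $(10q)^s\beta^{rq}$ maximal simplices.
\end{lemma}

\begin{proof}
Their number is $10^{\sum_i(b_i+1)}\,D!/(D_1!\cdots D_s!)$, and the first factor is at most $10^{rq/2+s}$. Put $p_i=4\cdot5^{i-1}/q$. Then $\sum_ip_i<1$, $p_i\ge1/q$ and $D_i=rqp_i+1$. By the multinomial theorem,
\[
\frac{D!}{D_1!\cdots D_s!}\le\prod_ip_i^{-D_i}\le q^s\exp\Big(rq\sum_{j\ge0}\tfrac45\,5^{-j}\log\big(\tfrac54\,5^{j}\big)\Big)=q^s\Big(\frac{5^{5/4}}4\Big)^{rq}.\qedhere
\]
\end{proof}

The next lemma uses a leading monomial computation of the kind that is familiar from equipartition problems \cite{MVZ}.

\begin{lemma}\label{lem:BU}
Let $h_g:Z\to\R^r$, $g\in G$, be continuous maps with $h_{g+g'}(g'z)=h_g(z)$ for all $g,g',z$. Then there is $z\in Z$ at which all the $h_g$ agree.
\end{lemma}

\begin{proof}
The quotient of the regular real representation of $G$ by the constants is a sum of complex lines, one for each pair $\pm\chi$ of nonzero characters $\chi=(\chi_1,\dots,\chi_s)\in\Z_5^s$. Take $r$ copies of this quotient and form the associated bundle over $Z/G$. If the lemma fails, this bundle has a section without zeros.

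The space $Z/G$ is the product of the lens spaces $\Sigma_i/\Z_5$. Let $y_i$ be the mod $5$ Chern class of the canonical line bundle on the $i$th factor. By the K\"unneth formula, the $y_i$ generate a subring $\mathbb F_5[y_1,\dots,y_s]/(y_1^{b_1+1},\dots,y_s^{b_s+1})$ of $H^*(Z/G;\mathbb F_5)$. Up to sign, the Euler class of our bundle is
\[
\prod_{\pm\chi}(\chi_1y_1+\dots+\chi_sy_s)^r .
\]
Exactly $2\cdot5^{i-1}$ pairs $\pm\chi$ have their last nonzero coordinate in position $i$. In the lexicographic order with $y_s>\dots>y_1$, the leading monomial of the product is therefore $y_1^{b_1}\cdots y_s^{b_s}$. So the Euler class is nonzero, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Let $\Delta\subset\R^n$ be the simplex with vertices $e_1,\dots,e_n$, and let $f:\Delta\to\R^d$ be generic. Let $\gamma$ be the largest fraction of the $d$-faces whose images have a common point. For $x\in\R^d$ and $j\ge1$, let $P_j(x)$ be the probability that $x$ lies in the image of the face spanned by $j$ independent uniformly random vertices, which need not be distinct. Put $\eta=rd^2/n$. By genericity, $P_j(x)\le\eta$ for $j<r$, and $P_r(x)\le\gamma+\eta$. We show that
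\[
P:=\max\{\gamma+\eta,\ \eta^{1/(r+1)}\}\ge\beta^{-r}.
\]
The theorem then follows by letting $n\to\infty$. We may assume that $P\le1$.

First we claim that if $(n_g)_{g\in G}$ are positive integers with sum $D+1$, then
\begin{equation}\label{eq:prod}
\prod_{g\in G}P_{n_g}(x)\le P^{q-s}\qquad\text{for every }x.
\end{equation}
Suppose that $k_-$ of the $n_g$ are less than $r$ and $k_+$ are greater than $r$. Then $k_+-rk_-\le\sum_g(n_g-r)\le s$. The product is at most $P^{(r+1)k_-}P^{q-k_--k_+}\le P^{q-s}$, as claimed.

Now choose $u_0,\dots,u_D\in[n]$ independently and uniformly. A maximal simplex $\zeta$ of $Z$ splits the ranks $0,\dots,D$ into classes $R_g$, $g\in G$, according to the values of its vertices. Call $\zeta$ \emph{good} if every $R_g$ is nonempty and the $q$ faces spanned by the sets $\{e_{u_j}:j\in R_g\}$ have images with a common point. These $q$ faces are independent. As $x$ varies, the family of faces whose images contain $x$ takes at most $2^{2^n}$ values. By \eqref{eq:prod}, each $\zeta$ is good with probability at most $2^{2^n}P^{q-s}$.

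On the other hand, some $\zeta$ is always good. For a point $z=\sum_v\lambda_vv$ of $Z$, written in barycentric coordinates, put
\[
m_g(z)=\sum_{v\text{ of value }g}\lambda_v\,e_{u_{\operatorname{rank}(v)}}\in\R_{\ge0}^n .
\]
Define the continuous map $\hat f:\R^n_{\ge0}\to\R^r$ by $\hat f(\lambda u)=(\lambda,\lambda f(u))$ for $\lambda\ge0$ and $u\in\Delta$. Lemma~\ref{lem:BU}, applied to $h_g=\hat f\circ m_g$, gives a point $z$ at which every $m_g(z)$ has coordinate sum $1/q$ and $f(q\,m_g(z))$ does not depend on $g$. Any maximal simplex containing $z$ is good.

By Lemma~\ref{lem:count} and the union bound,
\[
1\le(10q)^s\beta^{rq}\,2^{2^n}P^{q-s}.
\]
Take $q$th roots and let $s\to\infty$, with $n$ and $f$ fixed. This gives $\beta^rP\ge1$.
\end{proof}

\section{An overlap theorem for families of maps}\label{sec:family}

From now on $d\ge2$. Given a map $g$ from a complex to $\R^d$, we say that a $d$-face $\sigma$ \emph{surrounds} $x$ if either $x\in g(\partial\sigma)$, or $g|_{\partial\sigma}$ has nonzero winding number about $x$. This implies that $x\in g(\sigma)$. Failing to surround is an open condition on the pair $(g,x)$.

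In the next proposition each point $x$ is allowed its own map $F_x$. The conclusion is that this freedom does not help to keep the points lightly covered.

\begin{proposition}\label{prop:family}
Let $\Delta$ be a simplex with $M$ vertices, let $B\subset\R^d$ be a closed cube, and let $F:B\times\Delta\to\operatorname{int}B$ be continuous. Write $F_x=F(x,\cdot)$. Suppose that for every $x\in B$,
\begin{enumerate}
\item[(a)] at most a $\gamma$-fraction of the $d$-faces surround $x$ under $F_x$;
\item[(b)] for each $j<d$, at most a $\xi$-fraction of the $j$-faces $\tau$ satisfy $x\in F_x(\tau)$.
\end{enumerate}
Then $\gamma\ge\ct(d)-\xi-o(1)$, where $o(1)$ depends only on $d$ and $M$ and tends to $0$ as $M\to\infty$.
\end{proposition}

\begin{proof}
Put $h(x,u)=x-F_x(u)$. This map has no zeros on $\partial B\times\Delta$. By openness and Lebesgue's covering lemma, there are a triangulation $T$ of $B$ and points $x_t\in B$, one for each simplex $t$ of $T$, with the following two properties for all $x\in t$. A face that surrounds $x$ under $F_x$ also surrounds $x_t$ under $F_{x_t}$. A face $\tau$ with $x\in F_x(\tau)$ also has $x_t\in F_{x_t}(\tau)$.

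Perturb $h$ to a map $h'$ without zeros on the $(d-1)$-skeleton of the cell complex $T\times\Delta$. Take the perturbation so small that the linear homotopy from $h$ to $h'$ has no zeros on any closed cell on which $h$ has none. For $\dim t+\dim\tau=d$, let $\alpha(t,\tau)\in\Z$ be the winding number of $h'|_{\partial(t\times\tau)}$ about $0$. Then $\alpha$ is a cellular cocycle on $T\times\Delta$, and it vanishes for $t\subset\partial B$. It has two further properties.
\begin{enumerate}
\item[(i)] For each vertex $u$ of $\Delta$ we have $\sum_{\dim t=d}\alpha(t,u)=1$, since $h(\cdot,u)$ has winding number $1$ on $\partial B$.
\item[(ii)] If $\alpha(t,\tau)\ne0$, then $h$ has a zero on $t\times\tau$. If moreover $t$ is a vertex, then $\tau$ surrounds $t$ under $F_t$.
\end{enumerate}

\medskip\noindent\emph{The case $d=2$.} Here we follow Gromov's argument \cite{Gr,MW}. Work modulo $2$, write $\alpha_t=\alpha(t,\cdot)$, and let $\|\cdot\|$ be the density of the support of a cochain on $\Delta$. Then $\|\alpha_v\|\le\gamma$ for vertices $v$ of $T$, and $\|\alpha_t\|\le\xi$ for edges and triangles $t$. Also $\delta\alpha_t$ is the sum of $\alpha_{t'}$ over the facets $t'$ of $t$.

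For a vertex $v$, the $2$-cocycle $\alpha_v$ is the coboundary of the $1$-cochain $uu'\mapsto\alpha_v(ouu')$, for every vertex $o$ of $\Delta$. Averaging over $o$ gives a cochain $a_v$ with $\delta a_v=\alpha_v$ and $\|a_v\|\le\gamma$. For an edge $e=vv'$, the cochain $a_v+a_{v'}+\alpha_e$ is a cocycle. It therefore equals $\delta s_e$ for a $0$-cochain $s_e$ with $\|s_e\|\le\frac12$, and
\[
2\|s_e\|(1-\|s_e\|)\le\|\delta s_e\|\le2\gamma+\xi .
\]
On $\partial B$ all these cochains vanish. For a triangle $t$, the $0$-cochain $\alpha_t+\sum_{e\subset t}s_e$ is a cocycle, hence a constant. By (i), the sum of these constants over all $t$ is $1$, so one of them is $1$. Thus some $e$ has $\|s_e\|\ge(1-\xi)/3$. It follows that $\gamma\ge\frac29-\xi$, and $\frac29=\ct(2)$.

\medskip\noindent\emph{The case $d\ge3$.} We construct a single map of $K_M^r$ with small overlap. Let $T'$ be the barycentric subdivision of $T$. For $t\not\subset\partial B$, let $t^*$ be the oriented dual block of $t$, a chain in $T'$. Passing to dual blocks turns coboundaries in $(T,\partial B)$ into boundaries, up to sign. Hence, with signs that depend only on dimensions,
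\[
\psi(\tau)=\pm\sum_t\alpha(t,\tau)\,t^*
\]
is a chain map from the $d$-skeleton of $\Delta$ to $T'$. By (i) it preserves the augmentation. Let $U_\tau\subset T'$ be the union of the blocks $t^*$ such that $\alpha(t,\tau')\ne0$ for some $\tau'\subseteq\tau$.

Each point $x$ lies in $U_\sigma$ for at most a $\gamma$-fraction of the $d$-faces $\sigma$. Indeed, let $t_0$ be the smallest simplex of $T$ containing $x$. If $x\in t^*$ then $t\subseteq t_0$. So by (ii), $x\in U_\sigma$ implies that $\sigma$ surrounds some $x'\in t_0$ under $F_{x'}$. Then $\sigma$ surrounds $x_{t_0}$ under $F_{x_{t_0}}$, and (a) applies.

We enlarge the $U_\tau$ to highly connected complexes by attaching thin cones. Go through the nonempty faces $\tau$ of dimension at most $d$, in order of increasing dimension, and define abstract simplicial complexes
\[
A_\tau=U_\tau\cup\bigcup_{\tau'\subsetneq\tau}W_{\tau'},\qquad W_\tau=A_\tau\cup\big(a_\tau*A_\tau^{(d-2)}\big),
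\]
where $a_\tau$ is a new vertex. The $(d-2)$-skeleton of $W_\tau$ lies in a cone, so $W_\tau$ is $(d-2)$-connected. Let $W$ be the union of all these complexes. Define $\pi:W\to\R^d$ to be the inclusion on $T'\cap W$, to send the $a_\tau$ to successively chosen generic points, and to be affine on simplices. Put $N_\tau=\pi(W_\tau)\setminus\pi(A_\tau)$.

We claim that no point lies in $d+1$ of the sets $N_\tau$. We show inductively that the points lying in at least $j$ of the sets constructed so far are covered by finitely many flats of dimension at most $d-j$. Let $E$ be one of these flats, with $E=\R^d$ for $j=0$. Let $A$ be the affine hull of the image of a simplex of $A_\tau^{(d-2)}$, and write $a=\pi(a_\tau)\notin A$. The part of $N_\tau$ contributed by the cone over this simplex lies in $\operatorname{aff}(a,A)\setminus A$. If $E\subseteq A$, this misses $E$. Otherwise fix $x\in E\setminus A$. A generic $a$ lies outside the proper flat $\operatorname{aff}(x,A)$, so $x\notin\operatorname{aff}(a,A)$, and $E\cap\operatorname{aff}(a,A)$ is a proper subflat of $E$. This proves the claim.

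Next we build a continuous $g:K_M^r\to W$ with $g(\tau)\subseteq W_\tau$ for all $\tau$. For $j=\dim\tau\le d-1$ we construct, by induction on $j$, the map $g|_\tau$ and a singular chain $\Theta\tau$ in $W_\tau$ with
\[
\partial\Theta\tau=g_\#\tau-\psi\tau-\Theta\partial\tau .
\]
By connectivity, $g$ extends from $\partial\tau$ to $\tau$ within $W_\tau$. The right-hand side is then a reduced $j$-cycle of $W_\tau$. If $j\le d-2$, it bounds. If $j=d-1$, its class is represented by a sphere, by the Hurewicz theorem, which applies because $d\ge3$. After subtracting this sphere from the extension, the cycle bounds. Finally, let $\sigma$ be a $d$-face. The cycle $g_\#\partial\sigma=\partial(\psi\sigma+\Theta\partial\sigma)$ bounds in $W_\sigma$. By the Hurewicz theorem again, $g$ extends over $\sigma$ within $W_\sigma$.

We have $\pi g(\sigma)\subseteq U_\sigma\cup\bigcup_{\tau\subseteq\sigma}N_\tau$. Each point lies in at most $d$ sets $N_\tau$, and each $\tau$ lies in at most an $r/M$-fraction of the $d$-faces. Hence $\ct(K_M^r)\le\gamma+dr/M$.
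\end{proof}

\section{Cubical expanders}\label{sec:cubes}

\subsection{Definition and existence}

We consider finite $m$-dimensional cube complexes $Q$ equipped with a map $y\mapsto(y_1,\dots,y_m)$ to $[0,1]^m$ that is an isomorphism on each $m$-cube. We require that, for some $q_1,\dots,q_m$, the link of every vertex be the join of $m$ sets, the $i$th of which consists of $q_i$ edges in direction $i$. The $m$-cubes are called \emph{chambers}. Their set $\Omega$ carries the uniform probability measure.

Every cell has a \emph{type} $\theta\in\{0,1,*\}^m$, which records its image in $[0,1]^m$. The chambers that contain it form a grid $\prod_{\theta_i\ne*}[q_i]$. Let $P_{i,a}$ be the orthogonal projection of $L^2(\Omega)$ onto the functions that depend only on the facet $\{y_i=a\}$ of a chamber. By the grid structure, projections belonging to different directions commute.

\begin{definition}
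The complex $Q$ is a \emph{cubical $\lambda$-expander} if $\|P_{i,0}P_{i,1}g\|\le\lambda\|g\|$ for every $i$ and every $g\in L^2(\Omega)$ of mean zero.
\end{definition}

For $I\subseteq[m]$, let $Q_I=\{y\in Q:y_i=\frac12\text{ for all }i\notin I\}$. Its chambers are the sets $\omega\cap Q_I$ with $\omega\in\Omega$. If $Q$ is a cubical $\lambda$-expander, then so is $Q_I$, in dimension $|I|$.

\begin{proposition}[Jordan--Livn\'e]\label{prop:JL}
For every $m$ and $\lambda>0$ there is a sequence of $m$-dimensional cubical $\lambda$-expanders, all with the same $q_1,\dots,q_m$, whose numbers of vertices tend to infinity with consecutive ratios tending to $1$.
\end{proposition}

\begin{proof}
Take distinct primes $p_1,\dots,p_m\equiv1\pmod4$ with $2\sqrt{p_i}/(p_i+1)\le\lambda$. Let $\Lambda$ be the group, modulo scalars, of Hamilton quaternions with integer coefficients that are congruent to $1$ modulo $2$ and whose norm is a product of powers of the $p_i$. It acts simply transitively on the vertices of the product of the $(p_i+1)$-regular trees of the groups $PGL_2(\mathbb Q_{p_i})$; see \cite{Mo}. For a large prime $\ell\equiv1\pmod{4p_1\cdots p_m}$, reduction modulo $\ell$ maps $\Lambda$ onto $PSL_2(\mathbb F_\ell)$; see \cite{LPS}. Let $\Gamma$ consist of the elements of the kernel that preserve the bipartition of every tree. This is a congruence subgroup, since the last condition can be imposed by requiring the norm to be a square modulo suitable auxiliary primes.

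Let $Q$ be the quotient of the product of trees by $\Gamma$. The bipartitions give the map to $[0,1]^m$. Since $PSL_2(\mathbb F_\ell)$ is perfect, $Q$ has $2^m|PSL_2(\mathbb F_\ell)|$ vertices. The assertion about ratios follows from the prime number theorem for progressions.

For each $i$, form the bipartite graph whose edges are the chambers, each joining its facets $\{y_i=0\}$ and $\{y_i=1\}$. By \cite[Theorem 3.1]{JL}, over $\mathbb Q$ and with the trivial local system, this graph is connected and its eigenvalues other than $\pm(p_i+1)$ have absolute value at most $2\sqrt{p_i}$. (The weight two case of the Ramanujan--Petersson conjecture used there is a classical theorem.) This gives the required bound on $P_{i,0}P_{i,1}$.
\end{proof}

\subsection{Sampling}

A point $y$ of a chamber defines a probability measure $\mu_y$ on the vertices of that chamber: round each coordinate independently, to $1$ with probability $y_i$ and to $0$ otherwise. This measure does not depend on the choice of a chamber containing $y$. For $\phi:V(Q)^r\to[0,1]$ put $\phi[y]=\int\phi\,d\mu_y^{\otimes r}$, and let $\bar\phi$ be the average of $\phi[y]$ over the centers $y$ of the chambers.

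\begin{lemma}\label{lem:sample}
Let $Q$ be an $m$-dimensional cubical $\frac12$-expander, let $b\ge1$ and $\e>0$, and put $C=2^{rb+2}\e^{-2}$. For every $\phi:V(Q)^r\to[0,1]$ there is $J\subseteq[m]$ with $|J|\le bC$ such that the following holds whenever $I\subseteq[m]\setminus J$ and $|I|\le b$. All but a fraction $C(1-2^{-r-1})^{m-b}$ of the chambers $\omega$ satisfy
\[
|\phi[y]-\bar\phi|\le\e\qquad\text{for all }y\in\omega\cap Q_I .
\]
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformly random $r\times m$ matrix of zeros and ones. Its rows specify $r$ vertices in each chamber $\omega$. Let $\phi_\pi(\omega)$ be the value of $\phi$ on them. Write $\pi_I$ for the submatrix of columns in $I$, and put $g_{I,\alpha}=\E[\phi_\pi\mid\pi_I=\alpha]\in L^2(\Omega)$. For $y\in\omega\cap Q_I$, the number $\phi[y]$ is a convex combination of the numbers $g_{I,\alpha}(\omega)$. There are at most $2^{rb}$ values of $\alpha$.

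Call a set $I$ with $|I|\le b$ \emph{biased} if the mean of some $g_{I,\alpha}$ differs from $\bar\phi$ by more than $\e/2$. Put $u(\pi)=\E_\omega\phi_\pi(\omega)-\bar\phi$. If $I$ is biased, then $\E[u\mid\pi_I]$ has squared norm greater than $1/C$. For disjoint sets $I$ these conditional expectations are projections of $u$ onto orthogonal subspaces, and $\|u\|\le1$. So a maximal family of disjoint biased sets has at most $C$ members. Let $J$ be its union. Then no set disjoint from $J$ is biased.

It remains to bound the variance of $g_{I,\alpha}$. Let $P_\pi$ be the product of the $P_{i,a}$ over those $i\notin I$ for which the $i$th column of $\pi$ is constant, with value $a$. This is an orthogonal projection, and it fixes $\phi_\pi$. Conditioning on $\pi_I=\alpha$, we get for every unit vector $h$ of mean zero
\[
\langle g_{I,\alpha},h\rangle=\E\langle\phi_\pi,P_\pi h\rangle\le\big(\E\|P_\pi h\|^2\big)^{1/2}=\langle h,(\E P_\pi)h\rangle^{1/2}.
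\]
Moreover,
\[
\E P_\pi=\prod_{i\notin I}\Big((1-2^{1-r})\mathrm{Id}+2^{-r}(P_{i,0}+P_{i,1})\Big).
\]
Orthogonal projections satisfy $\|P+P'\|\le1+\|PP'\|$. So on functions of mean zero each factor has norm at most $1-2^{-r-1}$, and the variance of $g_{I,\alpha}$ is at most $(1-2^{-r-1})^{m-b}$. Now apply Chebyshev's inequality, with deviation $\e/2$, to each $\alpha$.
\end{proof}

\subsection{Avoiding a small set of chambers}

We use the nerve theorem in the following form \cite[Theorem 10.6]{Bj}. If a finite complex is covered by subcomplexes, and every nonempty intersection of $t\ge1$ of them is $(j-t+1)$-connected, then the complex is $j$-connected if and only if the nerve is.

\begin{lemma}\label{lem:link}
Let $L$ be a subcomplex of a join $A_1*\dots*A_h$ of nonempty finite sets, and let $\xi<1/h!$. Suppose that for every face $\tau$ of $L$, including the empty face, and every $A_j$ disjoint from $\tau$, we have $\tau\cup\{v\}\in L$ for all but a $\xi$-fraction of the $v\in A_j$. Then $L$ is $(h-2)$-connected.
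\end{lemma}

\begin{proof}
For $h\le1$ this is immediate, so let $h\ge2$. The stars of the vertices of $L$ in $A_h$ are contractible and cover $L$. For $2\le t\le h$, the intersection of $t$ of these stars is the intersection of the corresponding links. It satisfies the hypothesis with $h-1$ and $t\xi$ in place of $h$ and $\xi$. By induction it is $(h-3)$-connected, and in particular nonempty. Thus the nerve contains the full $(h-1)$-skeleton of a simplex, and the nerve theorem applies with $j=h-2$.
\end{proof}

The next lemma says that a small set of chambers can be removed, along with a few others, without changing the homotopy groups in low dimensions. The forcing rule in its proof is a relative of the ``fat faces'' of \cite{EK}.

\begin{lemma}\label{lem:core}
For every $n\ge3$ there are $\lambda_0,\delta_0,C_0>0$ with the following property. Let $Q$ be an $n$-dimensional cubical $\lambda_0$-expander, and let $\cB\subseteq\Omega$ have density $\delta\le\delta_0$. Then there is a union $Y$ of closed chambers outside $\cB$ that contains all but a $C_0\delta$-fraction of the chambers, and for which the pair $(Q,Y)$ is $(n-1)$-connected.
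\end{lemma}

\begin{proof}
Put
\[
\eta=\frac1{2\cdot3^n\,n!},\qquad A=\frac{16n}\eta,\qquad\lambda_0=\frac\eta{8n},\qquad\delta_0=\frac{\eta}{8A^n}.
\]
For a set $R$ of cells, let $|R|_\theta$ be its density among the cells of type $\theta$, and put $\|R\|=\sum_\theta A^{\dim\theta-n}|R|_\theta$.

Let $\rho$ be a cell of type $\theta$, with $\theta_j\ne*$. A \emph{$j$-extension} of $\rho$ is one of the $q_j$ cells that have $\rho$ as a facet and extend it in direction $j$. We say that $R$ \emph{forces} $\rho$ if, for some $j$, at least an $\eta$-fraction of the $j$-extensions $\sigma$ of $\rho$ are such that $\sigma$, or its facet opposite to $\rho$, belongs to $R$. Let $\cF(R)$ be the set of forced cells. It is monotone in $R$. We claim that
\begin{equation}\label{eq:contract}
\|R\|\le2\delta_0\quad\Longrightarrow\quad\|\cF(R)\|\le\tfrac12\|R\|.
\end{equation}

Fix $\theta$ and $j$. Let $\theta^*$ be the type of the $j$-extensions and $\theta'$ that of their opposite facets. By Markov's inequality, the cells of type $\theta$ with at least an $\eta/2$-fraction of their $j$-extensions in $R$ have density at most $(2/\eta)|R|_{\theta^*}$. Next let $g\in L^2(\Omega)$ indicate that the face of type $\theta'$ is in $R$. The fraction of opposite facets that lie in $R$ is given by the function $P_{j,\theta_j}P_{j,\theta'_j}g$. This has mean $|R|_{\theta'}\le\eta/4$ and variance at most $\lambda_0^2|R|_{\theta'}$. So it is at least $\eta/2$ on a set of density at most $16\lambda_0^2\eta^{-2}|R|_{\theta'}$. Each type occurs at most $2n$ times as $\theta^*$ and at most $n$ times as $\theta'$. Summing, we get
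\[
\|\cF(R)\|\le\Big(\frac{4n}{\eta A}+\frac{16n\lambda_0^2}{\eta^2}\Big)\|R\|\le\tfrac12\|R\|,
\]
which proves \eqref{eq:contract}.

Call $R$ \emph{closed} if $\cF(R)\subseteq R$. Let $Y(R)$ be the subcomplex of cells that have no face in $R$, where a cell counts as a face of itself. Suppose that $R$ is closed, that $\tau\in Y(R)$, and that $j$ is not a direction of $\tau$. We claim that
\begin{equation}\label{eq:thick}
\text{all but a $3^n\eta$-fraction of the $j$-extensions of $\tau$ belong to $Y(R)$.}
\end{equation}
Indeed, for each of the at most $3^n$ faces $\rho$ of $\tau$, the $j$-extensions of $\tau$ correspond bijectively to those of $\rho$. Every new face of a $j$-extension of $\tau$ is the corresponding extension of some $\rho$, or its opposite facet. No such $\rho$ is forced, because none is in $R$. This gives \eqref{eq:thick}. In particular, $Y(R)$ is a union of chambers.

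Define $R_0=\cB$ and $R_{i+1}=\cB\cup\cF(R_i)$. These sets increase, and $\|R_i\|\le2\delta$ by \eqref{eq:contract}. So they stabilize at a closed set $R_\infty\supseteq\cB$ with $\|R_\infty\|\le2\delta$. Put $Y=Y(R_\infty)$. It contains no chamber of $\cB$, and it omits at most a fraction $\sum_\theta|R_\infty|_\theta\le2A^n\delta$ of the chambers.

To prove connectivity we empty $R_\infty$ one cell at a time. Let $R\subseteq R_\infty$ be closed and nonempty. By \eqref{eq:contract} there is $\rho\in R\setminus\cF(R)$. Then $R'=R\setminus\{\rho\}$ is closed, because $\cF(R')\subseteq\cF(R)\subseteq R'$. The complex $Y(R)$ consists of the cells of $Y(R')$ that do not contain $\rho$. If $\rho\notin Y(R')$, the two complexes are equal. Otherwise $Y(R')$ is obtained from $Y(R)$ by attaching a cone over $\partial\rho*L$, where $L$ is the link of $\rho$ in $Y(R')$. By \eqref{eq:thick} and Lemma~\ref{lem:link}, $L$ is $(n-\dim\rho-2)$-connected. Hence $\partial\rho*L$ is $(n-2)$-connected, and the pair $(Y(R'),Y(R))$ is $(n-1)$-connected. Iterating until we reach $Y(\emptyset)=Q$ completes the proof.
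\end{proof}

By a \emph{grid triangulation} of a cube $B\subset\R^d$ we mean a subdivision into congruent subcubes, each with the staircase triangulation. Each vertex then lies in at most $r!$ simplices of dimension $d$.

\begin{proposition}\label{prop:section}
There are $\lambda,\delta\in(0,\frac12)$, depending only on $d$, with the following property. Let $Q$ be an $m$-dimensional cubical $\lambda$-expander and let $T$ be a grid triangulation of $B$. Assign to each vertex $v$ of $T$ an $r$-element set $I_v\subseteq[m]$, and put $I_t=\bigcup_{v\in t}I_v$. Assign to each $d$-simplex $t$ a set $\cB_t\subseteq\Omega$ of density at most $\delta$. Then there is a continuous $y:B\to Q$ such that, for every $d$-simplex $t$ and every $x\in t$, the point $y(x)$ lies in $\omega\cap Q_{I_t}$ for some chamber $\omega\notin\cB_t$.
\end{proposition}

\begin{proof}
We have $r\le|I_t|\le r^2$. Choose $\lambda$, $\delta_0$ and $C_0\ge1$ so that Lemma~\ref{lem:core} holds in all these dimensions, and put $\delta=\delta_0(2^rr!\,C_0)^{-d}$. We define subcomplexes $Y_t\subseteq Q_{I_t}$ in order of decreasing dimension of $t$. If $\dim t<d$, let $\cB_t$ be the set of $\omega\in\Omega$ such that $\omega\cap Q_{I_{t'}}\not\subseteq Y_{t'}$ for some $t'\supsetneq t$. In all cases, obtain $Y_t$ by applying Lemma~\ref{lem:core} to $Q_{I_t}$ and $\cB_t$. This is legitimate because, by induction, $\cB_t$ has density at most $(2^rr!\,C_0)^{d-\dim t}\delta$. The pairs $(Q_{I_t},Y_t)$ are $d$-connected, and $Y_t\subseteq Y_{t'}$ whenever $t\subseteq t'$.

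Let $o$ be the center of a chamber, so that $o$ lies in every $Q_I$. We construct $h:B\times[0,1]\to Q$ with
\[
h(B\times\{0\})=\{o\},\qquad h(t\times[0,1])\subseteq Q_{I_t},\qquad h(t\times\{1\})\subseteq Y_t,
\]
by induction on $\dim t$. When we reach $t$, the map $h$ is already defined on the disc $(t\times\{0\})\cup(\partial t\times[0,1])$. It sends this disc into $Q_{I_t}$ and its boundary into $Y_t$. The disc has dimension at most $d$, so it can be homotoped into $Y_t$, within $Q_{I_t}$ and relative to its boundary. This homotopy extends $h$ to $t\times[0,1]$. Take $y=h(\cdot,1)$.
\end{proof}

\section{Optimal sparse constructions---Proof of Theorem~\ref{thm:main}}\label{sec:main}

It suffices to prove the theorem with $O(\e)$ in place of $\e$, for small $\e$.

\subsection{A weighted construction}

Given a cubical expander $Q$ and $N\ge1$, let $X$ be the simplicial complex on $V=V(Q)\times[N]$ whose faces are the subsets of the sets $V(\omega)\times[N]$, $\omega\in\Omega$. Choose a uniformly random chamber $\omega$, and then $r$ independent uniformly random elements of $V(\omega)\times[N]$. For a family $E$ of $d$-faces, let $\nu(E)$ be the probability that these elements are distinct and form a member of $E$. Given $f:X\to\R^d$, let $E_x$ be the family of $d$-faces that surround $x$.

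\begin{proposition}\label{prop:weighted}
Let $\lambda$ be as in Proposition~\ref{prop:section}, and let $m$ be sufficiently large in terms of $d$ and $\e$. Let $Q$ be an $m$-dimensional cubical $\lambda$-expander with sufficiently many vertices, and let $N\ge1$. For every generic $f:X\to\R^d$ there is $x$ with $\nu(E_x)\ge\ct(d)-\e$. If $f$ is affine and in general position, there is $x$ with $\nu(E_x)\ge c(d)-O(\e)$.
\end{proposition}

\begin{proof}
Put $\gamma=\max_x\nu(E_x)$. Let $\phi_x(v_0,\dots,v_d)$ be the probability that, for independent uniform $a_j\in[N]$, the vertices $(v_j,a_j)$ are distinct and form a member of $E_x$. Then $\bar\phi_x=\nu(E_x)\le\gamma$. Let $J_x$ be given by Lemma~\ref{lem:sample} for $\phi_x$, with $b=r^2$.

Take a cube $B$ containing $f(X)$ in its interior. Choose a grid triangulation $T$ of $B$ so fine that each $d$-simplex $t$ has a point $x_t\in B$ with the following properties. For all $x\in t$ we have $E_x\subseteq E_{x_t}$, and every face whose image contains $x$ has an image containing $x_t$. Since $m$ is large, we can give each vertex $v$ of $T$ an $r$-element set $I_v\subseteq[m]$ that avoids $J_{x_t}$ for all $d$-simplices $t\ni v$. Then $I_t$ avoids $J_{x_t}$.

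Let $\cB_t$ consist of the chambers $\omega$ such that either $V(\omega)\times[N]$ meets the set $S_{x_t}$ from the definition of genericity, or $\phi_{x_t}[y]>\gamma+\e$ for some $y\in\omega\cap Q_{I_t}$. The first condition holds for a fraction at most $d^22^m/|V(Q)|$ of the chambers, and Lemma~\ref{lem:sample} bounds the second. So $\cB_t$ has density at most $\delta$ when $m$, and then $|V(Q)|$, are large. Proposition~\ref{prop:section} now gives a continuous $y:B\to Q$ such that, for every $x\in B$,
\begin{enumerate}
\item[(A)] $\phi_x[y(x)]\le\gamma+\e$;
\item[(B)] $y(x)$ lies in a chamber $\omega$ such that no face of $V(\omega)\times[N]$ of dimension less than $d$ has $x$ in its image.
\end{enumerate}

We turn $y$ into a family of maps of one simplex. Let $L$ be a large integer, and let $\Delta$ be the simplex on $[L]^m\times[N]$, which has $M=L^mN$ vertices. For $y\in Q$ and $z\in[L]^m$, let $y^z$ be the point of the smallest closed cell containing $y$ that has coordinates
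\[
y^z_i=\min\{1,\max\{0,\,Ly_i-z_i+1\}\}.
\]
It is well defined and continuous in $y$, because coordinates equal to $0$ or $1$ are unchanged. View points of $X$ as probability measures on its faces. Let $\Phi_y:\Delta\to X$ be the affine map that sends the vertex $(z,a)$ to $\mu_{y^z}\otimes\delta_a$.

For fixed $y$, the point $y^z$ is a vertex of $Q$ for all but an $m/L$-fraction of the $z$. For these $z$ we call $(z,a)$ \emph{integral}; its image is a vertex of $X$. Also, the average of $y_i^z$ over $z_i$ is $y_i$. Hence the average of $\mu_{y^z}$ over $z$ is $\mu_y$.

Put $F_x=f\circ\Phi_{y(x)}$, and consider a face of $\Delta$ of dimension at most $d$ whose vertices are integral for $y(x)$. By (B), its image under $F_x$ misses $x$ unless $\Phi_{y(x)}$ maps it isomorphically onto a $d$-face of $X$. In that case it surrounds $x$ exactly when that $d$-face is in $E_x$. Thus condition (b) of Proposition~\ref{prop:family} holds with $\xi=dm/L$. Sampling $r$ vertices of $\Delta$ independently, we also see that the fraction of $d$-faces that surround $x$ is at most
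\[
\phi_x[y(x)]+\frac{rm}L+\frac{r^2}M .
\]
By (A) and Proposition~\ref{prop:family}, letting $L\to\infty$, we obtain $\gamma+\e\ge\ct(d)$.

For affine $f$ we argue as in \cite{FGLNP}, using Corollary 1.9 of that paper. It states that, for all $h\ge h_0(d,\e)$, every finite set in $\R^d$ and every point $x$, the set has an equipartition into $h$ parts with the following property: for all but an $\e$-fraction of the $r$-tuples of parts, either all or none of the transversal simplices contain $x$. Fix such an $h\ge1/\e$. Take a point $x$ that lies in at least a $(c(d)-\e)$-fraction of all simplices spanned by $f(V)$, and let $V_1,\dots,V_h$ be the resulting partition of $V$. For at least a $(c(d)-O(\e))$-fraction of the $r$-tuples of parts, all transversal simplices contain $x$, and hence surround it.

Apply Lemma~\ref{lem:sample}, with $I=\emptyset$ and accuracy $\e/h$, to the $h$ functions
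\[
(v_0,\dots,v_d)\mapsto|(\{v_0\}\times[N])\cap V_i|/N ,
\]
whose means are $|V_i|/|V|$. If $m$ is large, then for all but an $\e$-fraction of the chambers $\omega$, each $V_i$ contains at least a $(1-2\e)/h$-fraction of $V(\omega)\times[N]$. Therefore $\nu(E_x)\ge c(d)-O(\e)$.
\end{proof}

\subsection{Removing the weights}

Fix $m$ as in Proposition~\ref{prop:weighted}, with $2^m\ge1/\e$, and take $Q$ from the sequence in Proposition~\ref{prop:JL}. For an $r$-element set $A$ of vertices of some chamber, let $w(A)$ be the number of chambers that contain $A$. Then $1\le w(A)\le\Pi:=q_1\cdots q_m$, and for every vertex $v$,
\[
\sum_{A\ni v}w(A)=\Pi\binom{2^m-1}{d}=:W .
\]
Given a large $k$, put
\[
N=\big\lceil k^{1/(d-1/2)}\big\rceil,\qquad p=\frac{(1-\e)k}{WN^d}.
\]
Thus $p$ is of order $N^{-1/2}$. We replace the weights by random sparsification, in the spirit of \cite{DK}.

Call a subset of $[N]^r$ \emph{special} if it is the support of a sum of $r$ real functions, each independent of one of the coordinates. These sums form a vector space of dimension at most $rN^d$. The zero set of a member of this space is determined by a basis of the evaluation functionals at its zeros. So there are at most $(N^r+1)^{rN^d}$ special sets.

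For each $w\le\Pi$, form $R_w\subseteq[N]^r$ by keeping every tuple independently with probability $wp$. If $k$ is large, then with positive probability the following hold for all $w$.
\begin{enumerate}
\item[(1)] Each $a\in[N]$ occurs in each position in $(1\pm\e)wpN^d$ tuples of $R_w$.
\item[(2)] $|R_w\cap Y|\ge wp\,(|Y|-\e N^r)$ for every special $Y$.
\end{enumerate}
Indeed, by Chernoff's bound each instance of (1) fails with probability at most $2\exp(-c'N^{d-1/2})$, and each instance of (2) with probability at most $\exp(-c'N^{d+1/2})$. Here $c'>0$ does not depend on $k$. Fix such sets $R_w$.

Order each $A$ as $\{v_0,\dots,v_d\}$. Let $H_0$ be the hypergraph on $V$ whose hyperedges are the sets $\{(v_0,a_0),\dots,(v_d,a_d)\}$ with $(a_0,\dots,a_d)\in R_{w(A)}$, for all $A$. By (1), all degrees lie between $(1-2\e)k$ and $k$, and $H_0$ has at most $(1+\e)pN^r\sum_Aw(A)$ hyperedges.

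Let $f:X\to\R^d$ be generic and let $x\in\R^d$. Let $Y_A\subseteq[N]^r$ be the set of tuples whose face over $A$ belongs to $E_x$. If $A\times[N]$ avoids $S_x$, then $Y_A$ is special. To see this, note that the facets of these faces miss $x$. Each winding number is therefore the alternating sum of the values, on the facets, of a fixed singular cocycle of $\R^d\setminus\{x\}$. The remaining sets $A$ have total weight at most $d^2W$, which is less than $\e\sum_Aw(A)$ when $Q$ is large.

The quotient $\sum_Aw(A)|Y_A|\big/\big(N^r\sum_Aw(A)\big)$ is the probability of $E_x$ in the experiment defining $\nu$, conditioned on the $r$ vertices of $Q$ being distinct. So it is at least $\nu(E_x)-r^22^{-m}$. By (2), the point $x$ is covered by at least a $(\nu(E_x)-O(\e))$-fraction of the hyperedges of $H_0$. Proposition~\ref{prop:weighted} gives
\[
\ct(H_0)\ge\ct(d)-O(\e),\qquad c(H_0)\ge c(d)-O(\e).
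\]

It remains to adjust the number of vertices and the degrees. Given a large $n$, take the largest $Q$ in the sequence with $N|V(Q)|\le n$, and add $o(n)$ isolated vertices to $H_0$ so that it has $n$ vertices. Define the deficiency of a vertex to be $k$ minus its degree. The total deficiency is at most $3\e kn$, and it is divisible by $r$.

While the total deficiency is positive, list vertices $v_0,\dots,v_d$, each occurring at most as often as its deficiency. Since $n$ is large and all degrees are at most $k$, there are $d$ disjoint hyperedges containing no $v_j$ and no neighbor of any $v_j$. Order the vertices of each of them, and replace them by $r$ new hyperedges, the $j$th of which consists of $v_j$ and the $j$th vertex of each. This lowers the total deficiency by $r$ and creates no repeated hyperedge. We end with a $k$-regular hypergraph $H$ that differs from $H_0$ in an $O(\e)$-fraction of its hyperedges. Any map on $H$ extends to $H\cup H_0$, affinely if the map is affine. So both overlap numbers drop by at most $O(\e)$, and Theorem~\ref{thm:main} follows.\qed

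\section{The matching upper bound---Proof of Proposition~\ref{prop:upper}}\label{sec:upper}

Fix $M\ge r$ and a map of $K_M^r$ that attains $\ct(K_M^r)$. Extend it to a map $f$ of the full simplex on $[M]$. Color the vertices of $H_j$ independently and uniformly with colors from $[M]$. Each hyperedge meets only $o(|E(H_j)|)$ others, so by Chebyshev's inequality the following hold with probability tending to $1$. Each $r$-subset of $[M]$ is the set of colors of at most a fraction $\binom Mr^{-1}+o(1)$ of the hyperedges. At most a fraction $r^2/M+o(1)$ of the hyperedges have a repeated color. Composing $f$ with the simplicial map given by such a coloring shows that
\[
\limsup_j\ct(H_j)\le\ct(K_M^r)+r^2/M .
\]
The hypergraphs $H_j=K_j^r$ satisfy the hypothesis. For them, taking the lower limit over $M$ shows that the limit $\ct(d)$ exists. For general $H_j$, letting $M\to\infty$ proves the proposition.\qed

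\section{Concluding remarks}

For fixed $d$, $\e$ and $k$, the hypergraphs of Theorem~\ref{thm:main} can be constructed deterministically in time polynomial in $n$. The only random objects are the sets $R_w$, whose size does not depend on $n$, and they can be found by exhaustive search. We have not tried to optimize $k_0$.

Theorem~\ref{thm:main} and Proposition~\ref{prop:upper} identify the optimal constant for bounded degree with $\ct(d)$, but we have not determined $\ct(d)$ for any $d\ge3$. Nor do we know whether $\ct(d)=c(d)$. Bukh, Matou\v{s}ek and Nivasch \cite{BMN} conjecture that the upper bound for $c(d)$ in \eqref{eq:known} is sharp. This would replace the base $5.91\ldots$ of Theorem~\ref{thm:exp} by $e$, at least for affine maps, and it remains open. The base in our proof is governed by the number of maximal simplices of $Z$, so a smaller complex with the same properties would improve it. By Theorem~\ref{thm:main}, any improvement for complete hypergraphs carries over to bounded degree.

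\end{document}
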